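\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem*{MT}{Main Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Non-integrable dimers at arbitrary attractive coupling]{Non-integrable dimers at arbitrary attractive coupling: Gaussian free field fluctuations at almost every tilt}
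\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider close-packed dimers on the square lattice with a finite-range interaction that is attractive for the height function, and otherwise arbitrary in form and in strength. The plaquette model at any coupling $\lambda\ge0$ is an example. For almost every tilt, we prove that the height fluctuations in a planar domain converge to the Dirichlet Gaussian free field. The stiffness matrix is the Hessian of the surface tension, and we show that its determinant is at least $(\log2)^2$, whatever the interaction. The tilt is imposed by a soft boundary condition. The boundary data, together with a weight $q^{\rm volume}$ with $q\to1$, give the profile a generic curvature that vanishes in the limit. The proof uses no exact solution, reflection positivity or small coupling. It combines a Ward identity generated by lattice translations with stochastic localization and the FKG inequality.
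\end{abstract}
\maketitle

\section{Introduction}

A two-dimensional discrete random surface in a rough phase is expected to fluctuate like a Gaussian Free Field (GFF), with a stiffness given by the Hessian of its surface tension. The prediction makes no reference to the microscopic interaction; see \cite{S} for a general formulation. For the determinantal dimer model it is a theorem \cite{K,KOS}. Giuliani, Mastropietro and Toninelli \cite{GMT17,GMT} showed that the GFF survives weak non-integrable perturbations, at zero and then at general tilt, and that its amplitude equals an anomalous critical exponent. Their method is a convergent expansion around free fermions, so it is confined to small coupling.

Far from the free-fermion point, the known proofs of a GFF limit for dimer and vertex models rest on integrability or on reflection positivity. A generic interaction has neither property, and a generic tilt breaks the reflection symmetries even when the interaction has them. In this paper we obtain the GFF when none of these tools is available. The only structural hypothesis is the FKG lattice condition for the height function.

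\begin{MT}
Consider a dimer model on $\Z^2$ with an attractive finite-range interaction of any strength, and let $\sigma$ be its surface tension. For almost every tilt $u$, the Hessian $A=D^2\sigma(u)$ exists and $\det A\ge(\log2)^2$. If the surface is softly pinned outside a domain $D$ to a profile of tilt $u$ with a generic, vanishing curvature, then its centered fluctuations converge to the GFF in $D$ with covariance $(-\nabla\cdot A\nabla)^{-1}$.
\end{MT}

Theorems \ref{th:1} and \ref{th:2} are the precise statements. In the normalization of \cite{GMT}, the amplitude of the limit field is $\pi/\sqrt{\det D^2\sigma(u)}$. For determinantal dimers $\det D^2\sigma=\pi^2$ \cite{KOS}, and one recovers the amplitude $1$. The curvature leaves no trace in the limit, but the proof needs it. In particular, we do not prove convergence for the exactly flat, translation-invariant Gibbs state; see Remark \ref{rem:scope}.

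The proof has three ingredients. The first is a symmetry. If the mean profile is $u\cdot x+\frac{\eps}{2L}x\cdot Qx$, a lattice translation by $y$ changes it by $u\cdot y+\frac\eps L y\cdot Qx$, up to a negligible term. For $|y|$ of order $1/\eps$ and $u$ irrational, these changes approximate every affine function of order one, modulo integers. On the other hand, such a translation does not move the macroscopic fluctuation field. An integer-valued surface thus acquires a continuous symmetry under affine shifts.

The second ingredient is thermodynamic. A covariance is a derivative of the mean height with respect to a force. If the boundary data and $q$ are slightly random, an integration by parts computes certain averaged covariances from the limit shape alone.

The third ingredient converts this partial information into the full scaling limit. We observe the surface through a Gaussian noise of variance $1/t$ and let $\Gamma_t$ be the conditional covariance. For a Gaussian field with precision operator $\LL$ one would have $\Gamma_t(t+\LL)g=g$ for all $g$. The symmetry gives this identity for affine $g$. By the FKG inequality, $t\Gamma_t$ is essentially a Markov kernel, and positivity together with the averaged covariances extends the identity to quadratic $g$. As in Korovkin's approximation theorem, the action of such a kernel on quadratics determines its action on all smooth functions when $t$ is large. A maximum principle then brings the identity back to $t=0$.

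\subsection{Related works}
The closest results are those of \cite{GMT17,GMT}. Their renormalization group has recently been applied to the rough-to-frozen transition \cite{GMRT} and, by Laslier and Lubetzky \cite{LL}, to interfaces of the three-dimensional Ising model. Outside the perturbative regime, Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} proved convergence to the GFF for the six-vertex model at zero tilt with $-1\le\Delta\le-1/2$, and related the variance to the second derivative of the free energy. See \cite{ADHLM} for bounded domains, and the preprints \cite{O1,O2} for the balanced six-vertex model with $0<c\le2$ and for Lipschitz functions on the triangular lattice. These results concern untilted states of symmetric models.

For general discrete surfaces with the FKG property, Sheffield \cite{S} and Lammers and Tassy \cite{LT} proved the variational principle and the strict convexity of $\sigma$. Our proof of Theorem \ref{th:1} recombines two copies of the surface, as in Sheffield's cluster swapping, and gives a quantitative form of strict convexity. For continuous heights with uniformly convex potential, the GFF limit is due to \cite{NS,GOS}, and the identification of the stiffness with $D^2\sigma$ to \cite{ArW}.

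We borrow two general ideas. Stochastic localization was introduced by Eldan \cite{E}; we use its Bayesian form \cite{EM}, which is closely related to the Polchinski flow \cite{BBD}. Extracting exact identities from a small random perturbation is familiar from disordered systems \cite{AW,GG}.

\subsection{Organization of the article}
Section \ref{sec:model} defines the model and states the results. Section \ref{sec:thermo} contains the thermodynamic input, including the proof of Theorem \ref{th:1}. Section \ref{sec:ward} introduces the noisy observation and derives the Ward identity. Theorem \ref{th:2} is proved in Section \ref{sec:proof}, using a stability property of the FKG inequality whose proof is given in Section \ref{sec:fkg}. The variational principle is proved in the Appendix.

\section{Model and main results}\label{sec:model}

\subsection{Dimers and height function}
We label the faces of the square lattice by $x\in\Z^2$ and call them sites. Let $c_x$ be the $2\Z^2$-periodic function equal to $0,\frac14,\frac12,\frac34$ at $(0,0),(1,0),(1,1),(0,1)$. A \emph{height function} is a function $h$ on $\Z^2$ with
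\[
h_x\in c_x+\Z,\qquad |h_x-h_y|<1\quad\text{for neighboring }x,y.
\]
The edges across which $h$ changes by $\pm3/4$ form a dimer covering, and this identifies dimer coverings with height functions modulo integer constants. By a height function on a subset of $\Z^2$ we mean a restriction. Height functions are closed under the pointwise maximum $\vee$ and minimum $\wedge$.

Let $d(x,y)=\max_h(h_y-h_x)$. We recall \cite{T,CKP} that $d(x,y)=\frac12|x-y|_\infty+O(1)$, and that values $h_x\in c_x+\Z$ given on a subset extend to a height function if and only if $h_y-h_x\le d(x,y)$ there. The possible tilts form the square $\NN=\{|u_1|+|u_2|\le\frac12\}$, whose interior we denote by $\NN^\circ$. The increment between two neighbors has one positive and one negative possible value. Hence
\begin{equation}\label{eq:taut}
h_y-h_x=d(x,y)\quad\text{if $h$ increases along a lattice path from $x$ to $y$.}
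\end{equation}

\subsection{Definition of the model}
Let $U(h)$ be a real function of finitely many heights, with $U(h+1)=U(h)$. The Hamiltonian $H$ is the sum of the translates of $U$ by $2\Z^2$. In a box we keep the translates supported in the box, and on a torus one translate from each class. No reflection or rotation symmetry is assumed.

\begin{Assumption}\label{ass}
The interaction is attractive:
\[U(h\vee h')+U(h\wedge h')\le U(h)+U(h').\]
\end{Assumption}

Edge weights are linear in $h$, so they satisfy Assumption \ref{ass}. So does any convex function of a difference $h_x-h_y$. If $e,e'$ are the two vertical edges of the face $x$ and $\mathbf 1_e,\mathbf 1_{e'}$ are their occupation numbers, then
\[
-\lambda\mathbf 1_e\mathbf 1_{e'}=\tfrac\lambda2\big(h_{x+(1,0)}-h_{x-(1,0)}\big)^2-\tfrac\lambda2(\mathbf 1_e+\mathbf 1_{e'}),
\]
and similarly for horizontal edges. The two examples of \cite{GMT}, namely the non-integrable plaquette model \cite{A} and the dimer representation of the six-vertex model, are therefore covered for every $\lambda\ge0$.

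For $v\in\NN$, let $Z_n(v,\eta)$ be the sum of $e^{-H}$ over the height functions on $\{0,\dots,n-1\}^2$ with $h_0=0$ and $|h_x-v\cdot x|\le\eta n$ for all $x$. The \emph{surface tension} is
\begin{equation}\label{eq:sigma}
\sigma(v)=\lim_{\eta\downarrow0}\liminf_{n\to\infty}\big(-n^{-2}\log Z_n(v,\eta)\big).
\end{equation}
It is convex and continuous on $\NN$ (Proposition \ref{prop:var}). We call $u\in\NN^\circ$ \emph{regular} if $u\notin\mathbb Q^2$ and
\begin{equation}\label{eq:taylor}
\sigma(u+v)=\sigma(u)+\nabla\sigma(u)\cdot v+\tfrac12v\cdot Av+o(|v|^2)
\end{equation}
for a symmetric matrix $A$. By Alexandrov's theorem, almost every tilt is regular.

\subsection{Main results}
The first result shows that the stiffness cannot degenerate.

\begin{Theorem}\label{th:1}
Under Assumption \ref{ass}, for every smooth probability density $\beta$ with compact support in $\NN^\circ$,
\[
\det\Big(\int\beta\,D^2\sigma\Big)\ge(\log2)^2,
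\]
where $D^2\sigma$ is the distributional Hessian. Consequently $\sigma$ is strictly convex in $\NN^\circ$, and $\det A\ge(\log2)^2$ whenever \eqref{eq:taylor} holds.
\end{Theorem}

We now define the measure whose fluctuations we study. Fix a regular tilt $u$ and put $\Delta_A=\nabla\cdot A\nabla$. Identify $\T=\R^2/\Z^2$ with $[-\frac12,\frac12)^2$, and let $D$ be a Lipschitz domain with closure in the open square. Fix also:
\begin{itemize}
\item a smooth function $V_0\ge0$ on $\T$ that vanishes exactly on $\overline D$;
\item a smooth function $\psi_0$ on $\T$, equal to $\frac12x\cdot Qx$ near $\overline D$, where $Q$ is any invertible symmetric matrix;
\item any centered Gaussian random element $\zeta$, with full support, of the Banach space
\[\mathcal X=\{g\in C^3(\T):\ \Delta_Ag\text{ is constant on }D\}.\]
\end{itemize}
Set $\psi=\psi_0+\delta\zeta$. For $L$ even, let $u_L\in L^{-1}\Z^2$ tend to $u$. We consider the height functions for which
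\[\phi_x:=h_x-u_L\cdot x\]
is $L\Z^2$-periodic. Sums run over $\Z^2/L\Z^2$, functions on $\T$ are evaluated at $x/L$, and $\ip{g}{g'}=L^{-2}\sum_xg_xg'_x$. The measure is
\begin{equation}\label{eq:P}
\mathbb P(h)\propto\exp\Big\{-H(h)-\frac\eps L\sum_x(\Delta_A\psi)\,\phi_x-\frac{m^2}{2L^2}\sum_xV_0\,(\phi_x-\eps L\psi)^2\Big\}.
\end{equation}
Outside $D$, the last term pins the surface to a profile of tilt $u+O(\eps)$, and the pinning becomes rigid on the macroscopic scale as $m\to\infty$. Inside $D$ this term is absent and $\Delta_A\psi$ is constant. There, $\mathbb P$ is a Gibbs measure for the translation-invariant weight $e^{-H}q^{\sum h_x}$, with $L\log q=O(\eps)$.

Write $\mathbb E$ for the expectation under $\mathbb P$ at fixed $\zeta$, and $\mathbf P$ for the law of $\zeta$. Let $G_D$ be the inverse of $-\Delta_A$ in $D$ with zero boundary conditions.

\begin{Theorem}\label{th:2}
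Under Assumption \ref{ass}, let $u$ be regular. For every $f\in C_c^\infty(D)$ and $\eta>0$,
\[
\lim_{m\to\infty}\ \varlimsup_{\delta\to0}\ \varlimsup_{\eps\to0}\ \varlimsup_{L\to\infty}\ \mathbf P\Big(\Big|\log\mathbb E\,e^{\ip f{h-\mathbb Eh}}-\frac12\int fG_Df\Big|>\eta\Big)=0 .
\]
\end{Theorem}

\begin{Corollary}\label{cor}
There are deterministic sequences $\eps_L\to0$, $m_L\to\infty$ and $\psi_L\to\psi_0$ in $\mathcal X$ along which the variables $\ip f{h-\mathbb Eh}$, $f\in C_c(D)$, converge jointly in law to the GFF in $D$ with covariance $G_D$.
\end{Corollary}

After the linear change of coordinates $A^{-1/2}$, the limit is conformally invariant. It does not depend on $Q$, on $V_0$ or on the law of $\zeta$. It depends on the interaction only through $D^2\sigma(u)$.

\begin{Remark}\label{rem:scope}
The order of the limits means that $\eps$ and $\delta$ tend to zero slowly with $L$. We cannot set $\eps=0$ or $\delta=0$, or replace the soft pinning by a prescribed microscopic boundary condition. We also say nothing about repulsive interactions or about the dimer-dimer exponent. Thus Theorem \ref{th:2} does not contain the weak-coupling results of \cite{GMT}. Some tilts have to be excluded at strong coupling: for instance, the six-vertex model with $\Delta<-1$ is localized at $u=0$.
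\end{Remark}

\section{Surface tension and limit shape}\label{sec:thermo}

\subsection{Discrete convexity}
Given height functions $h,h'$, let $h^-$ and $h^+$ be obtained by rounding $(h_x+h'_x)/2$ down and up in $c_x+\Z$. They are height functions, and
\begin{equation}\label{eq:mid}
U(h^-)+U(h^+)\le U(h)+U(h').
\end{equation}
This is the midpoint convexity of discrete convex analysis \cite{M}. To prove it, work on a finite set. If $\max(h-h')=j+1\ge2$, replace $(h,h')$ by $(h\wedge(h'+j),(h-j)\vee h')$. This preserves the sum, does not increase $U(h)+U(h')$, and decreases $\sum|h-h'|$. Repeat, also with $h$ and $h'$ exchanged, until $|h-h'|\le1$. Then take the minimum and the maximum.

We combine \eqref{eq:mid} with the discrete Pr\'ekopa--Leindler inequality \cite{KL,HKS}. It states that if non-negative functions on $\Z^N$ satisfy
$F_1(a)F_2(b)\le F_3(\lfloor\frac{a+b}2\rfloor)F_4(\lceil\frac{a+b}2\rceil)$ for all $a,b$, then
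\begin{equation}\label{eq:PL}
\textstyle\sum F_1\sum F_2\le\sum F_3\sum F_4.
\end{equation}

We also need the variational principle of \cite{CKP,S,LT}, in the following form. Let $\mathcal O$ be the unit square or a torus $\R^2/\Lambda$, with $\Lambda\subset\Z^2$. On a torus we consider the height functions with $h_x-u_L\cdot x$ periodic under $L\Lambda$, where $L$ is even, $u_L$ belongs to the dual lattice of $L\Lambda$, and $u_L\to u\in\NN^\circ$. A \emph{profile} is a Lipschitz function $\varphi$ with $\varphi(0)=0$ and $\nabla\varphi\in\NN$; on a torus we require that $\varphi-u\cdot x$ be $\Lambda$-periodic. Let $Z_L(\varphi,\eta)$ be the sum of $e^{-H}$ over the height functions on $L\mathcal O$ with $h_0=0$ and $|h_x-L\varphi(x/L)|\le\eta L$ on a fundamental domain.

\begin{Proposition}\label{prop:var}
The function $\sigma$ is convex and continuous on $\NN$. For every profile,
\[\lim_{\eta\downarrow0}\varlimsup_{L\to\infty}L^{-2}\log Z_L(\varphi,\eta)\le-\int_{\mathcal O}\sigma(\nabla\varphi).\]
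On a torus, the reverse inequality holds with $\varliminf$ in place of $\varlimsup$.
\end{Proposition}

\subsection{Proof of Theorem \ref{th:1}}
Let $v_1,v_2\in\mathbb Q^2$ be linearly independent. After dividing both by a large integer, the lattice $\Lambda$ dual to $\Z v_1+\Z v_2$ lies in $\Z^2$. Let $Z(u)$ be the partition function on $\Z^2/L\Lambda$ at tilt $u$, with $h_0=0$. We claim that
\begin{equation}\label{eq:loops}
\sum_{i=1,2}Z(u+v_i/L)\,Z(u-v_i/L)\le Z(u)^2 .
\end{equation}
Write $Z(u+v/L)Z(u-v/L)=\sum_\Sigma Z_\Sigma(v)$, where $Z_\Sigma(v)$ is the weight of the pairs $(h,h')$ with $h+h'=\Sigma$. At fixed $\Sigma$, the constraint that $h$ and $\Sigma-h$ are height functions is preserved by taking rounded midpoints, and $h\mapsto U(h)+U(\Sigma-h)$ satisfies \eqref{eq:mid}. Hence \eqref{eq:PL} gives $Z_\Sigma(v)Z_\Sigma(-v)\le Z_\Sigma(0)^2$. Exchanging $h$ and $h'$ shows that $Z_\Sigma(v)=Z_\Sigma(-v)$, so $Z_\Sigma(v)\le Z_\Sigma(0)$.

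The function $\Sigma$ determines the edges occupied in exactly one of the two coverings. They form disjoint loops, and $h-h'$ changes only across them. If $v\ne0$ and $Z_\Sigma(v)>0$, some loop has a non-zero homology class $\gamma$. Since $h-h'$ is constant along one side of any such loop, $v\cdot\gamma=0$. Thus $Z_\Sigma(v_1)$ and $Z_\Sigma(v_2)$ cannot both be positive, and \eqref{eq:loops} follows by summing over $\Sigma$.

Let $s_i(u)$ be the second difference of $-\log Z$ with step $v_i/L$, so that \eqref{eq:loops} reads $e^{-s_1}+e^{-s_2}\le1$. By Proposition \ref{prop:var} and Jensen's inequality, $-L^{-2}\log Z\to\sigma/|\det(v_1,v_2)|$ locally uniformly in $\NN^\circ$. Average over $u$ with weights proportional to $\beta(u)$, use the convexity of the exponential, and sum by parts. With $\bar A=\int\beta D^2\sigma$, we get
\[
e^{-a_1}+e^{-a_2}\le1,\qquad a_i=\frac{v_i\cdot\bar Av_i}{|\det(v_1,v_2)|}.
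\]
By continuity this holds for all real bases. The basis can be chosen so that both $a_i$ are arbitrarily close to $(\det\bar A)^{1/2}$, which proves the bound. Letting $\beta$ concentrate at a point where \eqref{eq:taylor} holds gives the bound on $\det A$.

Strict convexity follows as in the Alexandrov--Heinz theorem. Suppose that $\sigma$ is affine on a segment in $\NN^\circ$. After a rigid motion and the subtraction of an affine function, $\sigma\ge0$ and $\sigma=0$ on $[-a,a]\times\{0\}$. Take $\beta=\beta_1(u_1)r^{-1}\beta_2(u_2/r)$, with $\beta_1$ supported in $(-a,a)$ and $\beta_2$ in $(1,2)$. Then $\bar A_{11}\le Cr$, so $\bar A_{22}\ge c/r$. The convex function $\bar\sigma(u_2)=\int\beta_1\sigma\,du_1$ therefore satisfies $\bar\sigma'(2r)-\bar\sigma'(r)\ge c'$ for all small $r$. This is impossible, because $\bar\sigma'$ is bounded near $0$. \qed

\subsection{The limit shape}
From now on $f\in C_c^\infty(D)$ and $m\ge1$ are fixed; $m$ is sent to infinity only at the end of Section \ref{sec:proof}. Put
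\[V=m^2V_0,\qquad \LL=-\Delta_A+V,\qquad p=\nabla\psi_0 .\]
By Theorem \ref{th:1}, $\LL$ is elliptic. Let $s$ be uniform on $[0,1]$ and independent of $\zeta$, and let $\mu$ be the probability measure proportional to $e^{-H-J}$, where
\[
J=\tfrac12\ip{V\phi}{\phi}-\ip{\eps L\,\LL\psi+sf}{\phi}.
\]
For $s=0$ this is $\mathbb P$, and
\begin{equation}\label{eq:laplace}
\log\mathbb E\,e^{\ip f{h-\mathbb Eh}}=\int_0^1(1-s)\Var_\mu\ip f\phi\,ds .
\end{equation}
It is therefore enough to compute a variance under $\mu$.

Let $\sigma_\eps(v)=\eps^{-2}\big(\sigma(u+\eps v)-\sigma(u)-\eps\nabla\sigma(u)\cdot v\big)$, with value $+\infty$ if $u+\eps v\notin\NN$. Let $\mathcal M$ be the compact convex set of minimizers of
\[
I(w)=\int_\T\Big(\sigma_\eps(\nabla w)+\tfrac12Vw^2-w\,\LL\psi\Big).
\]

\begin{Lemma}\label{lem:shape}
Fix $\psi$. The following holds, also when $sf$ is replaced by any bounded function.
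\begin{enumerate}
\item As $L\to\infty$, the uniform distance from $\phi/(\eps L)$ to $\mathcal M$ tends to zero in $L^1(\mu)$.
\item Every $w\in\mathcal M$ has $\|w\|_2\le C\|\psi\|_{C^2}$. As $\eps\to0$, $\|\nabla(w-\psi)\|_2+\|w-\psi\|_\infty\to0$ uniformly on $\mathcal M$.
\item Let $\xi=u+\eps\nabla w$ and $\FF=\{\xi\in\partial\NN\}$. Up to null sets, neither $\FF$ nor the restriction of $\xi$ to $\T\setminus\FF$ depends on $w\in\mathcal M$. Moreover $\eps^{-2}|\FF|\to0$ as $\eps\to0$.
\item Call $z\in\T$ $(n,\eta)$-flat if $|h_{\lfloor Lz\rfloor+x}-h_{\lfloor Lz\rfloor}-\xi(z)\cdot x|\le\eta n$ for $|x|_\infty\le n$. For fixed $\eps$ and $\eta$, the expected area of the set of points of $\T\setminus\FF$ that are not $(n,\eta)$-flat tends to zero as $L\to\infty$ and then $n\to\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Given the gradient of $h$, its additive constant is a discrete Gaussian variable of bounded variance. Hence $\|\phi\|_\infty\le CL(1+\|\psi\|_{C^2})$ up to Gaussian tails. Item (1) now follows from Proposition \ref{prop:var} and the compactness of the set of profiles. The term $s\ip f\phi$ is of order $L$ and does not affect the large deviations.

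By \eqref{eq:taylor}, $\sigma_\eps(v)\to\frac12v\cdot Av$ locally uniformly. Since $A>0$, $\sigma$ is convex and $\NN$ is bounded, also $\sigma_\eps(v)\ge c|v|^2$ for all $v$. The first bound in (2) follows from $I(w)\le I(0)$. Next,
\[
I(\psi+r)-I(\psi)=\int\Big(\Phi(x,\nabla r)+\tfrac12Vr^2\Big),
\]
where
\[
\Phi(x,v)=\sigma_\eps(\nabla\psi+v)-\sigma_\eps(\nabla\psi)-v\cdot A\nabla\psi\ge c'|v|^2-\theta_\eps,\qquad\theta_\eps\to0 .
\]
So $r=w-\psi$ tends to zero in $H^1$. For the uniform bound we use Stampacchia's truncation. Comparing $r$ with $r\wedge k$, $k>0$, gives $c'\int_{r>k}|\nabla r|^2\le\theta_\eps|\{r>k\}|$. Fix $k_0>0$. For small $\eps$ we have $|\{r>k_0\}|\le\frac12$. The Sobolev and Cauchy--Schwarz inequalities then give, for $j(k)=\int(r-k)_+$ and $k\ge k_0$,
\[
j(k)\le C\theta_\eps^{1/2}|\{r>k\}|^{3/2}=C\theta_\eps^{1/2}\big(-j'(k)\big)^{3/2}.
\]
Thus $j(2k_0)=0$ for small $\eps$. The same applies to $-r$, which proves (2).

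For two minimizers, $\sigma$ is affine between their tilts at almost every point. By strict convexity in $\NN^\circ$, the two tilts are equal or both lie on $\partial\NN$. On $\FF$ we have $|\nabla r|\ge c/\eps$ for small $\eps$. This proves (3).

For (4), extend $\sigma$ to a bounded continuous function on $\R^2$. Tile the torus by squares of even side $k$, up to a strip, and let $\nabla_kh$ be the average gradient in each square. Proposition \ref{prop:var} for the square, Jensen's inequality and compactness show that the sum of $\exp\{-H+k^2\sigma(\nabla_kh)\}$ over the configurations in one square, modulo constants, is at most $e^{o(k^2)}$. Multiplying over squares, we get for large $L$
\[
\sum_{h:\,h_0=0}e^{-H+L^2\int\sigma(\nabla_kh)}\le e^{\theta_kL^2},\qquad 0<\theta_k\to0 .
\]
Compare this with the lower bound on the partition function given by Proposition \ref{prop:var}. With probability tending to one, $\phi/(\eps L)$ is close to some $w\in\mathcal M$ and $\int\sigma(\nabla_kh)\le\int\sigma(\xi)+2\theta_k$. As $L\to\infty$ and then $k\to\infty$, any Young measure generated by such $\nabla_kh$ has as barycenter the tilt $\xi$ of a minimizer, and gives equality in Jensen's inequality. By strict convexity it is a Dirac mass off $\FF$. So $\nabla_kh\to\xi$ in measure on $\T\setminus\FF$.

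For $n\gg k$ and most $z\notin\FF$, the mean of $|\nabla_kh-\xi(z)|$ over the $n$-neighborhood of $Lz$ is therefore small. Since $h$ is Lipschitz, this implies that $z$ is $(n,\eta)$-flat.
\end{proof}

\subsection{Averaged covariances}
The symbol $\E$ denotes the average over all the randomness, including $\zeta$ and $s$. We write $o(1)$ for a quantity that vanishes when $L\to\infty$, $\eps\to0$, $\delta\to0$, in this order. For random quantities the convergence is in probability, and ``tight'' refers to the same limit.

Choose constants, independent of $m\ge1$, such that
\begin{equation}\label{eq:omega}
\omega=C_1(C_2-|p|^2)\in\mathcal X\quad\text{satisfies}\quad\omega\ge0,\quad\LL\omega\ge1 .
\end{equation}
This is possible because $\Delta_A|p|^2$ is a positive constant near $\overline D$, while $V$ is bounded below elsewhere.

Let $[F]$ be the Lipschitz constant of a function $F(h)$ for the norm $\|h\|_1=L^{-2}\sum|h_x|$. The functions $[F]\ip1\phi\pm F$ are increasing, and $\mu$ satisfies the FKG inequality \cite{FKG}. Therefore
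\begin{equation}\label{eq:fkgcov}
|\Cov_\mu(F,F')|\le[F][F']\Var_\mu\ip1\phi .
\end{equation}

\begin{Lemma}\label{lem:cov}
For $g\in\mathcal X$ and $\alpha\in C(\T)$,
\begin{equation}\label{eq:cov}
\E\Cov_\mu\big(\ip\alpha\phi,\ip{\LL g}\phi\big)=\int\alpha g+o(1).
\end{equation}
In particular $\E\Var_\mu\ip1\phi\le\int\omega+o(1)$. Moreover, for every $K$ the variable $\sup_{[F]\le K}\mu(e^{F-\mu(F)})$ is tight.
\end{Lemma}

\begin{proof}
First let $g$ belong to the Cameron--Martin space of $\zeta$, and let $\hat g$ be the centered Gaussian variable with $\E[\hat g\zeta]=g$. The covariance in \eqref{eq:cov} is the derivative of $\mu(\ip\alpha\phi)/(\eps\delta L)$ with respect to $\zeta$ in the direction $g$. By Gaussian integration by parts, its average equals
\[
\frac1\delta\,\E\Big[\hat g\,\frac{\mu(\ip\alpha\phi)}{\eps L}\Big]=\frac1\delta\,\E\Big[\hat g\int\alpha\psi\Big]+o(1)=\int\alpha g+o(1).
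\]
Here we used Lemma \ref{lem:shape}(1)--(2) and dominated convergence. The Cameron--Martin space is dense in $\mathcal X$, so it contains some $g_0$ with $\LL g_0\ge1$. This bounds $\E\Var_\mu\ip1\phi$, and \eqref{eq:fkgcov} then extends \eqref{eq:cov} to all of $\mathcal X$. The choice $\alpha=1$, $g=\omega$ gives the stated bound.

Let $F_0=\ip{\LL g_0}\phi$, and let $\ell(a)$ be the logarithm of its centered Laplace transform. The same computation for $\mu$ tilted by $e^{aF_0}$ bounds $\E\ell''(a)$, uniformly for bounded $a$. Hence $\ell(a)$ is tight. If $[F]\le K$, then $KF_0\pm F$ are increasing. Center all the variables. By the FKG and Jensen inequalities, $\mu(e^{2(KF_0+F)})\le e^{\ell(4K)}$. The Cauchy--Schwarz inequality gives $2\log\mu(e^F)\le\ell(4K)+\ell(-2K)$.
\end{proof}

\section{Noisy observation and Ward identity}\label{sec:ward}

We want to observe the surface in a way that is insensitive to small translations, so we observe block averages. Conditioning on block averages creates a weak repulsion inside each block, which violates the FKG lattice condition. We first explain how to keep the conditional covariances non-negative.

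\subsection{Blocks}\label{sec:blocks}
Take integers $R\ll\rho\ll S$. Fill the torus with $S\times S$ \emph{cells}, separated by corridors whose fixed width exceeds the range of $U$. The sites outside the cells form the \emph{grid}, which we take to contain the origin. In each cell, tile the part at distance more than $\rho+1$ from the grid by $R\times R$ \emph{blocks}, as far as possible. For a block $B$, let
\[
N_B=\frac1{2|B|}\sum_{x,y\in B}(\phi_x-\phi_y)^2,
\]
and let $\chi_B$ be the indicator that no path along which $h$ increases goes from $B$ to distance $\rho$ from $B$.

\begin{Proposition}\label{prop:fkg}
There is $\kappa_0=\kappa_0(U,R,\rho,S)>0$ with the following property. Let $\BB$ be any family of blocks, $0\le\kappa,\kappa'\le\kappa_0$ and $K>0$. Let $v_x$ be functions whose increments are bounded by $\kappa_0$ on the range of $h_x$ when $|h_0|\le K$. For all large $L$, the probability measure proportional to
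\begin{equation}\label{eq:pert}
\mathbf 1_{|h_0|\le K}\exp\Big\{-H+\sum_xv_x(h_x)-\kappa\sum_{B\in\BB}N_B+\kappa'\sum_{B\in\BB}\chi_BN_B\Big\}
\end{equation}
satisfies $\Cov(h_x,h_y)\ge0$ for all $x,y$.
\end{Proposition}

The proof is in Section \ref{sec:fkg}. From now on $\BB$ is the family of blocks with $\mu(\chi_B=0)\le R^{-3}$; it depends on $\zeta$ and $s$. The blocks of $\BB$ and the remaining single sites are the \emph{atoms} of a partition. Let $\Pi$ be the averaging over atoms, and set $X=\Pi\phi$. Write $(\tau_y\phi)_x=\phi_{x+y}$, and $\|\cdot\|$ for the norm associated with $\ip\cdot\cdot$.

\begin{Lemma}\label{lem:blocks}
For given $\eps,\delta$, one can let $R,\rho,S\to\infty$ with $L$ so that $S\le\log L$, $\kappa_0\ge L^{-1/4}$, and
\[
\big\|\Pi(\tau_y\phi-\phi)-\eps y\cdot p\big\|=o(1)\quad\text{under }\mu,
\]
for every $y=y(\eps)\in\Z^2$ with $\eps|y|$ bounded.
\end{Lemma}

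\begin{proof}
Fix $R$, and let $z\notin\FF$, so that $\xi(z)\in\NN^\circ$. If $z$ is $(2\rho,\eta)$-flat, with $\eta$ small and $\rho$ large depending on $\xi(z)$, then \eqref{eq:taut} shows that $\chi_B=1$ for a block $B$ containing $\lfloor Lz\rfloor$. Apply Lemma \ref{lem:shape}(4) and Markov's inequality. When $L$, $S$ and $\rho$ tend to infinity, in this order, the blocks of $\BB$ cover all of $\T\setminus\FF$ except for a vanishing area.

The sum of $\phi_{x+y}-\phi_x$ over a block telescopes. By Lemma \ref{lem:shape}(4) at scale $2R$, it follows that $\Pi(\tau_y\phi-\phi)\to\eps y\cdot\nabla w$ in measure on $\T\setminus\FF$ when we finally let $R\to\infty$. This function is bounded everywhere by $C|y|$. By a diagonal argument, the same convergence holds when $R,\rho,S$ grow slowly enough with $L$. The limit superior of $\|\Pi(\tau_y\phi-\phi)-\eps y\cdot\nabla\psi\|^2$ is then at most
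\[C|y|^2\big(|\FF|+\eps^2\|\nabla(w-\psi)\|_2^2\big).\]
This vanishes as $\eps\to0$, by Lemma \ref{lem:shape}(2)--(3). Finally $\nabla\psi\to p$ as $\delta\to0$.
\end{proof}

From here on, a continuous function on $\T$ is regarded as constant on each atom, by evaluating it at a chosen point of the atom. By \eqref{eq:fkgcov} and Lemma \ref{lem:cov}, replacing the variable $\ip\alpha\phi$ of Section \ref{sec:thermo} by $\ip\alpha X$ makes an error whose averaged variance is $o(1)$.

\subsection{Stochastic localization}
Fix a time horizon $T$. We add $T\to\infty$ as a last limit in the definition of $o(1)$; this is harmless, since $\mu$ does not depend on $T$. Define
\[
\tilde\mu\propto\mu\,\exp\Big\{-\frac T{2L^2}\sum_{B\in\BB}(1-\chi_B)N_B\Big\}.
\]
The exponent is non-positive, and its $\mu$-mean is $O(T/R)$ by the definition of $\BB$. So, uniformly in $\zeta$ and $s$,
\begin{equation}\label{eq:tilde}
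\tilde\mu\le(1+o(1))\mu .
\end{equation}

Sample $h$ from $\tilde\mu$ and observe $Y_t=tX+W_t$, $0\le t\le T$. Here $W$ is an independent standard Brownian motion in the range of $\Pi$, with scalar product $\ip\cdot\cdot$. The conditional law of $h$ given the observation up to time $t$ is
\[
\mu_t\propto\tilde\mu\,\exp\big\{\ip{Y_t}X-\tfrac t2\|X\|^2\big\}.
\]
Let $\Gamma_t(x,y)=\Cov_{\mu_t}(X_x,X_y)$ and $(\Gamma_tg)(x)=L^{-2}\sum_y\Gamma_t(x,y)g(y)$. The basic equation of stochastic localization \cite{E,EM} is
\begin{equation}\label{eq:sde}
d\Gamma_t=-\Gamma_t^2\,dt+d(\text{martingale}).
\end{equation}
Indeed, $\mu_t(X\otimes X)$ is a martingale, and $d\mu_t(X)=\Gamma_t(dY_t-\mu_t(X)dt)$, where $Y_t-\int_0^t\mu_{t'}(X)dt'$ is a Brownian motion.

We have $\ip{Y_t}X=\ip{Y_t}\phi$ and $\|X\|^2=\|\phi\|^2-L^{-2}\sum_\BB N_B$. Hence $\mu_t$, restricted to $|h_0|\le L^{3/2}$, has the form \eqref{eq:pert} with $\kappa=(T-t)/(2L^2)$ and $\kappa'=T/(2L^2)$. The increments of $v_x$ are $O(L^{-1/3})$, provided that $\|Y_t\|_\infty\le L^{5/3}$ and $\|\psi\|_{C^2}\le L^{1/4}$. These three restrictions fail with a probability smaller than any power of $L$, while all the variables below have moments polynomial in $L$. Up to errors that we absorb in $o(1)$, Proposition \ref{prop:fkg} therefore gives
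\begin{equation}\label{eq:pos}
\Gamma_t(x,y)\ge0\qquad\text{for all $x,y$ and }t\le T .
\end{equation}

For smooth $g$, define
\[
g_t=(t+\LL)g,\qquad e^g_t=\Gamma_tg_t-g,\qquad \DD_t(g,g')=-\E\ip{e_t^g}{g'_t}.
\]
The error $e_t^g$ would vanish for a Gaussian field with covariance $\LL^{-1}$. From \eqref{eq:sde} we get
\begin{equation}\label{eq:de}
de^g_t=-\Gamma_te_t^g\,dt+d(\text{martingale}),
\end{equation}
and hence
\begin{equation}\label{eq:diss}
\DD_t(g,g)=\DD_0(g,g)+\int_0^t\E\|e^g_{t'}\|^2dt'.
\end{equation}
We call $g$ \emph{exact} if the last integral is $o(1)$ for every fixed $t$. Exact functions form a vector space. By Lemma \ref{lem:cov} and \eqref{eq:tilde}, $\DD_0(g,g)$ is bounded for every smooth $g$, and
\begin{equation}\label{eq:D0}
\DD_0(g,g)\ge-o(1)\qquad\text{if }g\in\mathcal X .
\end{equation}
Since $\DD_t(g,g)\le\E\ip g{g_t}$, the integral in \eqref{eq:diss} is always bounded.

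\subsection{The Ward identity}

\begin{Lemma}\label{lem:ward}
The functions $1,p_1,p_2$ are exact.
\end{Lemma}

\begin{proof}
Let $g=b+z\cdot p$, with $b\in\R$ and $z\in\R^2$. Since $u\notin\mathbb Q^2$, we can choose $y\in2\Z^2$ and $n\in\Z$, depending on $\eps$, such that $\eps y\to z$ and $u\cdot y-n\to b$ as $\eps\to0$. The map $(\Theta h)_x=h_{x+y}-n$ preserves $H$. It sends $\phi$ to $\tau_y\phi+b_L$, where $b_L=u_L\cdot y-n$. By Lemma \ref{lem:blocks},
\begin{equation}\label{eq:shift}
\|X\circ\Theta-X-g\|=o(1).
\end{equation}

The density of $\Theta_*\mu$ with respect to $\mu$ is $e^F$, where $F=J-J\circ\Theta^{-1}$ is a sum of single-site terms with
\[
L^2\,\partial F/\partial\phi_x=\big[(V-\tau_yV)\phi+b_L\tau_yV+(\tau_y-1)(\eps L\,\LL\psi+sf)\big]_x .
\]
By Lemma \ref{lem:shape}, for a suitable $\eta=o(1)$ the event $\mathcal E=\{\|\phi/(\eps L)-\psi\|_\infty\le\eta\}$ has probability $1-o(1)$ under both $\mu$ and $\Theta_*\mu$. On $\mathcal E$ the last display equals, uniformly in $x$,
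\[
-(z\cdot\nabla V)\psi+bV+z\cdot\nabla\LL\psi+o(1)=\LL g+o(1).
\]
After modifying each single-site term outside the interval allowed by $\mathcal E$, we can write $F=\ip{\LL g}X+F'$ on $\mathcal E$, with $[F']=o(1)$. By \eqref{eq:fkgcov} and Lemma \ref{lem:cov}, $F'$ has variance $o(1)$, and all centered exponential moments involved are tight. Together with \eqref{eq:tilde}, this shows that $\Theta_*\tilde\mu$ is within $o(1)$ in total variation of $\tilde\mu$ tilted by $e^{\ip{\LL g}X}$.

Fix $t$. By \eqref{eq:shift} and the Cameron--Martin formula, the law of $(\Theta h,Y_t+tg)$ is within $o(1)$ in total variation of the law of $(h',tX(h')+W_t)$, where $h'$ has the tilted law. Condition on the second coordinate. We find that $\Theta_*\mu_t$ is within $o(1)$ of $\mu_t$ tilted by $e^{\Xi}$, where $\Xi=\ip{g_t}X$. Also, by \eqref{eq:shift}, $\Xi\circ\Theta=\Xi+\int gg_t+o(1)$.

Apply this to $ag$, for fixed $a\in(0,1]$. The centered exponential moments of $\Xi$ under $\mu_t$ are tight, since those under $\tilde\mu$ are. So $\ell(a)=\log\mu_t(e^{a\Xi})$ satisfies
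\[\ell'(a)-\ell'(0)=a\int gg_t+o(1),\]
and $\sup_{[0,1]}|\ell'''|$ is tight. Taking $a$ small gives $\ip{g_t}{\Gamma_tg_t}=\ell''(0)=\int gg_t+o(1)$ in probability. By Fatou's lemma, $\DD_t(g,g)\le o(1)$. Since $g\in\mathcal X$, \eqref{eq:diss} and \eqref{eq:D0} show that $g$ is exact.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{sec:proof}

In this section $t\ge1$, and $C_m$ denotes constants independent of $t$ and bounded by a power of $m$. Errors $o(1)$ that depend on $t$ are understood in $L^1_{\rm loc}(dt)$. Define
\[
\pi_t(F)=t\,\E\Big[L^{-4}\sum_{x,y}\Gamma_t(x,y)F(x,y)\Big].
\]
By \eqref{eq:pos}, $\pi_t$ is a symmetric positive measure on $\T\times\T$. We write $g_{xy}=g(x)-g(y)$.

\subsection{Quadratic functions}

\begin{Lemma}\label{lem:quad}
Every polynomial of degree at most two in $p$ is exact. Moreover $\pi_t(1)\le1+o(1)$, and
\begin{equation}\label{eq:moments}
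t\,\pi_t(|p_{xy}|^2)\le C_m+o(1),\qquad t\,\pi_t(|p_{xy}|^4)\le C_mt^{-1/2}+o(1).
\end{equation}
\end{Lemma}

\begin{proof}
Let $g=z\cdot p$ with $|z|=1$. By definition,
\[t\Gamma_t1=1+e_t^1-\Gamma_tV,\qquad t\Gamma_tg=g+e_t^g-\Gamma_t\LL g .\]
Lemma \ref{lem:ward} and \eqref{eq:pos} give $\pi_t(1)\le1+o(1)$. They also show that, for continuous $\alpha$, we have $\pi_t(\alpha\otimes1)=\int\alpha$ and $\pi_t(\alpha\otimes g)=\int\alpha g$, up to errors $C_m\|\alpha\|_\infty/t+o(1)$. Expanding $g_{xy}^2$ yields the first bound in \eqref{eq:moments}.

Let $\gamma,\gamma'$ be fixed polynomials in $p$. By the Cauchy--Schwarz inequality, $\pi_t(\alpha\otimes\gamma)=\int\alpha\gamma$ up to $C_m\|\alpha\|_\infty t^{-1/2}+o(1)$. Expanding the definition of $\DD_t$, we obtain
\[
\DD_t(\gamma,\gamma')=t\int\gamma\gamma'-t\,\pi_t(\gamma\otimes\gamma')-\int\gamma\LL\gamma'+O(C_mt^{-1/2})+o(1).
\]
Now form the combination $\DD_t(1,g^4)-4\DD_t(g,g^3)+3\DD_t(g^2,g^2)$. The terms $\int\gamma\gamma'$ and $\int V\gamma\gamma'$ cancel. So do the gradient terms, because $4\nabla g\cdot A\nabla g^3=3\nabla g^2\cdot A\nabla g^2$. The terms with $\pi_t$ add up to $-\frac t2\pi_t(g_{xy}^4)$. Since $1$ and $g$ are exact, $\DD_t(1,g^4)$ and $\DD_t(g,g^3)$ are $o(1)$. Therefore
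\begin{equation}\label{eq:key}
3\DD_t(g^2,g^2)+\tfrac t2\,\pi_t(g_{xy}^4)\le C_mt^{-1/2}+o(1).
\end{equation}
The function $g^2$ is quadratic on $D$, so it belongs to $\mathcal X$. By \eqref{eq:diss} and \eqref{eq:D0},
\[
3\int_0^t\E\|e^{g^2}_{t'}\|^2dt'+\tfrac t2\,\pi_t(g_{xy}^4)\le C_mt^{-1/2}+o(1).
\]
Both terms on the left are non-negative. This gives the second bound in \eqref{eq:moments}. The integral increases with $t$, while $C_mt^{-1/2}\to0$, so $g^2$ is exact. Polarization gives the products $p_ip_j$.
\end{proof}

\subsection{A maximum principle}

\begin{Lemma}\label{lem:kato}
For every smooth $g$, $\ \E\|e_0^g\|_1\le C_m\,t\,\E\|e_t^g\|_1+o(1)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:de}, \eqref{eq:pos} and Tanaka's formula, the drift of $|e_t^g|$ is pointwise at least $-\Gamma_t|e_t^g|$. Test this against $\omega_t=(t+\LL)\omega\ge1$, with $\omega$ as in \eqref{eq:omega}. The drift of $\ip{\omega_t}{|e_t^g|}$ is at least
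\[\ip{\omega-\Gamma_t\omega_t}{|e_t^g|}=-\ip{e_t^\omega}{|e_t^g|}.\]
Hence
\[
\E\|e_0^g\|_1\le\|\omega_t\|_\infty\E\|e_t^g\|_1+\int_0^t\E\big[\|e^\omega_{t'}\|\,\|e^g_{t'}\|\big]dt'.
\]
The last term is $o(1)$, because $\omega$ is exact by Lemma \ref{lem:quad} and the integral in \eqref{eq:diss} is bounded.
\end{proof}

Taking $g=\omega$ and averaging over $t\in[1,2]$ gives $\E\|e_0^\omega\|_1=o(1)$. In particular
\begin{equation}\label{eq:ui}
\ip1{\Gamma_01}\le\ip1{\Gamma_0\LL\omega}\le\|\omega\|_\infty+\|e_0^\omega\|_1
\end{equation}
is bounded up to an error of mean $o(1)$.

\subsection{General test functions}
The map $p$ is not injective on the torus, so \eqref{eq:moments} does not by itself exclude long jumps of $\pi_t$. The pinning term does. Choose open sets $\overline D\subset D_1\Subset D_2\Subset D_3$ in the open square, such that $p=Qx$ on $D_3$. We claim that, for some $c>0$,
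\begin{equation}\label{eq:tail}
\pi_t(D_j\times D_{j+1}^c)\le C_m\,t\,e^{-cm}+o(1),\qquad j=1,2 .
\end{equation}
Take smooth $\alpha\ge\mathbf 1_{D_j}$ and $\alpha'\ge\mathbf 1_{D_{j+1}^c}$ with disjoint supports. By \eqref{eq:sde} and \eqref{eq:pos}, each entry of $\Gamma_t$ is a supermartingale. So the left side of \eqref{eq:tail} is at most $t\,\E\ip\alpha{\Gamma_0\alpha'}+o(1)$. By \eqref{eq:tilde} and the exponential moments in Lemma \ref{lem:cov}, $\ip\alpha{\Gamma_0\alpha'}$ differs by $o(1)$ in probability from the corresponding covariance under $\mu$, which is non-negative. By \eqref{eq:ui}, its mean exceeds the mean of the latter by at most $o(1)$.

The function $\LL^{-1}\alpha'$ belongs to $\mathcal X$, because $\alpha'$ and $V$ vanish on $D$. Lemma \ref{lem:cov} therefore gives $\E\ip\alpha{\Gamma_0\alpha'}\le\int\alpha\LL^{-1}\alpha'+o(1)$. The two supports are separated by a region of positive width where $V\ge c'm^2$. By the standard exponential decay (Agmon) estimate, the integral is $O(e^{-cm})$. This proves \eqref{eq:tail}.

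Now let $g=\alpha_1\LL^{-1}f$, where $\alpha_1\in C_c^\infty(D_1)$ equals $1$ near $\overline D$. By elliptic regularity and the same decay estimate,
\begin{equation}\label{eq:g}
\|g\|_{C^3}\le C_m,\qquad\|\LL g-f\|_\infty\le C_me^{-cm}.
\end{equation}
For $x\in D_2$, let $\gamma^x$ be the second-order Taylor polynomial of $g$ at $x$, composed with $Q^{-1}p$. It is a polynomial of degree two in $p$, with coefficients bounded by $C_m$, and $\gamma^x(x)=g(x)$. Taylor's theorem on $D_3$ gives
\[
|(t+\LL)(g-\gamma^x)(y)|\le C_m\big(t|p_{xy}|^3+|p_{xy}|+t\mathbf 1_{y\notin D_3}\big).
\]
We use this in the identity
\[e_t^g(x)=e_t^{\gamma^x}(x)+\big(\Gamma_t(t+\LL)(g-\gamma^x)\big)(x).\]
The first term is a combination, with bounded coefficients, of the errors of six exact monomials. For $x\notin D_2$ we simply have $|e_t^g(x)|\le C_mt\,(\Gamma_t\mathbf 1_{D_1})(x)$. Summing over $x$,
\begin{align*}
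t\,\E\|e_t^g\|_1\le C_m\big[&t\,\pi_t(|p_{xy}|^3)+\pi_t(|p_{xy}|)\\
&+t\,\pi_t(D_2\times D_3^c)+t\,\pi_t(D_1\times D_2^c)\big]+o(1).
\end{align*}
By \eqref{eq:moments}, the Cauchy--Schwarz inequality and \eqref{eq:tail}, this is at most $C_m(t^{-1/4}+t^2e^{-cm})+o(1)$. Insert this bound in Lemma \ref{lem:kato} and average over $t\in[e^{cm/4},2e^{cm/4}]$. We get
\[\E\|e_0^g\|_1\le C_me^{-cm/16}+o(1).\]

\subsection{Conclusion}
We have $\ip f{\Gamma_0f}=\ip fg+\ip f{e_0^g}+\ip f{\Gamma_0(f-\LL g)}$. By the last bound, \eqref{eq:g} and \eqref{eq:ui},
\begin{equation}\label{eq:final}
\E\Big|\Var_{\tilde\mu}\ip fX-\int f\LL^{-1}f\Big|\le C_me^{-cm/16}+o(1).
\end{equation}
By \eqref{eq:tilde} and Lemma \ref{lem:cov}, $\Var_{\tilde\mu}\ip fX-\Var_\mu\ip f\phi=o(1)$ in probability. For a given $\zeta$, the exponential moments at one value of $s$ control those at every $s\in[0,1]$. So both variances are bounded, uniformly in $s$, by a tight function of $\zeta$, and the integral over $s$ of their absolute difference is also $o(1)$.

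As $m\to\infty$, the quadratic form of $\LL$ increases to the form of $-\Delta_A$ on $H_0^1(D)$. Hence $\int f\LL^{-1}f\to\int fG_Df$. Theorem \ref{th:2} now follows from \eqref{eq:laplace}, \eqref{eq:final} and Markov's inequality. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Take a countable rational vector space of functions in $C_c^\infty(D)$ that is uniformly dense in $C_c(D)$. By a diagonal argument, Theorem \ref{th:2} holds for all of them along some sequence $(\eps_L,\delta_L,m_L)$. The bound on $\E\Var\ip1\phi$ in Lemma \ref{lem:cov} is uniform in $m$ and holds at $s=0$. So we can select realizations $\zeta_L$, bounded in $\mathcal X$, for which these Laplace transforms converge and $\Var\ip1\phi$ stays bounded. By \eqref{eq:fkgcov}, convergence in law extends to all $f\in C_c(D)$. Joint convergence follows by linearity.
\end{proof}

\section{Stability of the FKG inequality}\label{sec:fkg}

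We prove Proposition \ref{prop:fkg}. Inside one cell, a covariance is either strictly positive or zero. A positive covariance survives a small perturbation. A zero covariance comes from an exact factorization, and the indicator $\chi_B$ is designed to respect it.

\subsection{Elementary moves}\label{sec:moves}
Let $h\le h'$ be distinct. A path along which $h$ decreases, started in $\{h<h'\}$, stays in this set. It cannot be continued forever: otherwise it would close up on the torus, and \eqref{eq:taut} would contradict $u_L\in\NN^\circ$. It therefore ends at a local minimum of $h$, where the height can be raised by one. Thus we can pass from $h$ to $h'$ by raising one site at a time.

The same holds for the restrictions $\eta\le\eta'$ of height functions to the grid, which form a lattice. Consequently, monotonicity of a function of $\eta$ can be checked on single raises. The FKG lattice condition can be checked on quadruples $\eta$, $\eta+\mathbf 1_y$, $\eta+\mathbf 1_{y'}$, $\eta+\mathbf 1_y+\mathbf 1_{y'}$, with $y\ne y'$.

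\subsection{One cell without perturbation}
Fix a cell $\mathcal C$, a grid configuration $\eta$, and a set $E$ of at most two grid sites at each of which $\eta$ can be raised. Let the heights in $\mathcal C$ vary, let $h_y\in\{\eta_y,\eta_y+1\}$ for $y\in E$, and fix the other grid heights. Let $\nu$ be the probability measure on these configurations defined by the terms of $H$ that involve $\mathcal C$. It satisfies the lattice condition. Up to translations and additive constants, only finitely many such measures occur, independently of $L$.

Call a site of $\mathcal C\cup E$ \emph{rigid} if its height is constant under $\nu$. On the other sites, the relation $\Cov_\nu(h_a,h_b)>0$ is transitive; compare \cite{F}. Indeed, the FKG inequality conditionally on $h_b$ gives
\[
\Cov_\nu(h_a,h_c)\ge\Cov_\nu\big(\nu(h_a|h_b),\nu(h_c|h_b)\big).
\]
If $h_a$ and $h_c$ are positively correlated with $h_b$, the right side is the covariance of two non-constant increasing functions of $h_b$, so it is positive. The non-rigid sites thus split into \emph{classes}. Different classes are uncorrelated. They are therefore independent, because the FKG inequality bounds the covariance of any two functions by a multiple of the sum of the covariances of their arguments. We need two more facts.

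(a) \emph{Neighboring non-rigid sites belong to the same class.} Their height difference takes at most two values, while the difference of two independent non-constant variables takes at least three.

(b) \emph{In every configuration, there is an increasing path from each rigid site of $\mathcal C$ to the grid.} Otherwise we could lower by one that site and all the sites reachable from it by increasing paths.

It follows that $\chi_BN_B$ is a function of the heights in a single class. If $B$ contains a rigid site, then $\chi_B\equiv0$ by (b). If not, $B$ lies in one class by (a). An increasing path from $B$ stays in this class until it meets a rigid site, and from there it can be continued to the grid. So $\chi_B=1$ exactly when no increasing path from $B$ within the class reaches distance $\rho$ or can step to a rigid site. This event depends only on the heights in the class.

\subsection{One cell with perturbation}
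Let $\tilde\nu$ be $\nu$ perturbed by the terms of \eqref{eq:pert}, other than $H$, that are supported in $\mathcal C$. We claim that, for $\kappa_0$ small,
\begin{equation}\label{eq:cell}
\Cov_{\tilde\nu}(h_a,h_b)\ge0\qquad\text{for all }a,b\in\mathcal C\cup E .
\end{equation}
Subtract a constant, so that $\phi$ is bounded in the cell. Expand $-\kappa N_B$, and set aside the products of heights from different classes:
\[
\kappa\mathcal K,\qquad\mathcal K=\frac2{R^2}\sum_{\{x,y\}}\phi_x\phi_y .
\]
The sum runs over pairs of sites in a common block of $\BB$ and in different classes; we call these pairs \emph{links}. Every other term of the perturbation involves at most one class. These other terms turn $\nu$ into a measure $\nu'$ under which the classes are still independent. For $\kappa_0$ small, the covariances within each class are still bounded below by some $c>0$. We have the convergent expansion in joint cumulants
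\[
\Cov_{\tilde\nu}(h_a,h_b)=\sum_{n\ge0}\frac{\kappa^n}{n!}\,\nu'\big(h_a;h_b;\underbrace{\mathcal K;\dots;\mathcal K}_{n}\big).
\]
A cumulant of $h_a$, $h_b$ and $n$ links vanishes unless the links connect the class of $a$ to that of $b$. If no chain of links does so, or if $a$ or $b$ is rigid, the covariance is zero. Otherwise let $n_0\ge0$ be the minimal length of such a chain. The terms with $n<n_0$ vanish. For $n=n_0$, the links of a non-zero term form a simple path of classes, and each class on the path contains exactly two of the variables. The cumulant is then the product of the $n_0+1$ covariances of these pairs, which is at least $c^{n_0+1}$. The remainder is $O(\kappa^{n_0+1})$, uniformly. This proves \eqref{eq:cell}.

\subsection{Proof of Proposition \ref{prop:fkg}}
Under \eqref{eq:pert}, the cells are independent given $\eta$. The weight of $\eta$ is the product of the cell partition functions and of factors supported on the grid, which satisfy the lattice condition. We use \eqref{eq:cell} three times, together with Section \ref{sec:moves}.
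\begin{itemize}
\item With $E=\{a,b\}$, it says that each cell partition function satisfies the lattice condition. Hence the law of $\eta$ satisfies the FKG inequality.
\item With $E=\{b\}$, it says that the conditional mean of $h_a$ given $\eta$ is increasing in $\eta$.
\item With $E=\emptyset$, it says that conditional covariances given $\eta$ are non-negative.
\end{itemize}
The covariance of $h_x$ and $h_y$ is the mean of their conditional covariance plus the covariance of their conditional means. Both are non-negative. \qed

\appendix
\section{Proof of Proposition \ref{prop:var}}

The argument is the standard one \cite{CKP,S,LT}; we include it to cover our definitions. The function $\sigma$ is bounded, since $U$ is bounded and each increment takes two values. It is lower semicontinuous, since $Z_n(v',\eta)\le Z_n(v,\eta+2|v-v'|)$.

\emph{Lower bound for piecewise affine profiles with tilts in $\NN^\circ$.} On a torus, first add $(u_L-u)\cdot x$ to $\varphi$. In each affine piece, of tilt $v$, choose a large $n$ that nearly attains the $\liminf$ in \eqref{eq:sigma}. Pack the piece with translates of the box of side $n$ by vectors of $2\Z^2$, at distance about $\sqrt\eta\,n$ from each other and from the boundary of the piece. In each box put any configuration counted by $Z_n(v,\eta)$, shifted by an integer so as to lie within $\eta n+2$ of $L\varphi(\cdot/L)$. The tilts are strictly inside $\NN$, so the extension criterion $h_y-h_x\le d(x,y)$ holds for $\eta$ small and $n$ large. The maximal extension has the required periodicity and stays at a distance from $L\varphi(\cdot/L)$ that is bounded uniformly in $L$. The corridors cost an energy $O(\sqrt\eta L^2)$. This proves the bound, on tori and on the square. For an affine profile on the square, it shows that $\liminf$ may be replaced by $\limsup$ in \eqref{eq:sigma} when $v\in\NN^\circ$.

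\emph{Convexity and continuity.} By \eqref{eq:mid} and \eqref{eq:PL}, for large $n$,
\[Z_n(v,\eta)Z_n(v',\eta)\le Z_n\big(\tfrac{v+v'}2,2\eta\big)^2 .\]
Hence $\sigma$ satisfies the midpoint inequality whenever $v'\in\NN^\circ$. Together with lower semicontinuity, this gives convexity in $\NN^\circ$ and continuity along segments from the interior to the boundary, hence convexity on $\NN$. A finite, convex, lower semicontinuous function on a polygon is continuous.

\emph{General lower bound.} Approximate a profile $\varphi$ on the torus by $(1-a)\varphi+a\,u\cdot x$ with $a$ small, mollify, and interpolate by a piecewise affine function. The integrals of $\sigma(\nabla\varphi)$ converge, because $\sigma$ is continuous and bounded.

\emph{Upper bound.} Fix $\theta>0$. By \eqref{eq:sigma} and the compactness of $\NN$, there is $\eta_0>0$ such that $\log Z_n(v,\eta_0)\le-n^2(\sigma(v)-\theta)$ for all $v\in\NN$ and all large $n$. By the Rademacher and Lebesgue differentiation theorems, all but an area $\theta$ of $\mathcal O$ is covered by disjoint squares of a small side $a$ with the following property. On each of them, $\varphi$ is within $\eta_0a/4$ of an affine function, whose tilt $v\in\NN$ is such that $\sigma(v)$ is within $\theta$ of the mean of $\sigma(\nabla\varphi)$. For $\eta\ll\eta_0a$, we bound $Z_L(\varphi,\eta)$ by the product of the corresponding $Z_n(v,\eta_0)$, $n\sim aL$, times $e^{C\theta L^2+O(L)}$. Letting $\theta\to0$ completes the proof. \qed

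\end{document}
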